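\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Beyond the Behrend barrier in the nonlinear Roth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A subset of $\{1,\dots,N\}$ containing no triple $x$, $x+y$, $x+y^2$ with $y\ne0$ has density $O_\varepsilon(\exp(-(\log N)^{6/11-\varepsilon}))$.
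\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Density bound}
The first effective bound for sets without the configuration $x$, $x+y$, $x+y^2$ is due to Peluse and Prendiville \cite{PP1}. They went on to show \cite{PP2} that such a subset of $\{1,\dots,N\}$ has $O(N/(\log N)^c)$ elements. Bounds of that shape have since been extended to longer and to higher-dimensional patterns \cite{PPS,SW,GMZ}. This paper gives a much stronger bound for the original pattern.

\begin{theorem}[Density bound]\label{main}
Let $\varepsilon>0$. If $A\subset\{1,\dots,N\}$ contains no triple $x$, $x+y$, $x+y^2$ with $y\ge1$, then
\[
|A|\ll_\varepsilon N\exp\bigl(-(\log N)^{6/11-\varepsilon}\bigr).
\]
\end{theorem}

The point of the exponent is that it exceeds $1/2$. Behrend \cite{Beh} constructed sets of density $\exp(-C\sqrt{\log N})$ without three-term arithmetic progressions. So the nonlinear pattern is forced at densities where the linear one is not.

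The exponent $1/2$ is also the one obtained by Green and Sawhney \cite{GS} for the subpattern $x$, $x+y^2$. For that two-point pattern a power saving has recently been announced \cite{OAI}; we make no use of it. We do not obtain a power saving for the three-point pattern, and we discuss the obstacle in \S\ref{last}.

\subsection{Inputs and antecedents}
Our main external input is a case of the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright \cite[Theorem 6.1]{KMPWW}. It descends from \cite{PP1,PP2,PPS} over $\Z$ and from \cite{CDR} over $\R$.

\begin{theorem}[Weyl inequality]\label{weyl}
There is $c>0$ with the following property. Let $\mathbb K=\Z$ and $1\le B\le M$, or let $\mathbb K=\R$, $B\ge1$ and $M>0$. Let $f_1,f_2\in L^2(\mathbb K^2)$. Suppose that for $j=1$ or $j=2$ the Fourier transform of $f_j$ in the $j$th variable vanishes within $BM^{-j}$ of every rational with denominator at most $B$ (when $\mathbb K=\R$, within $BM^{-j}$ of $0$). Then
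\[
\bigl\|\E_{M/2<y\le M}f_1(x_1+y,x_2)f_2(x_1,x_2+y^2)\bigr\|_{L^1(\mathbb K^2)}\ll B^{-c}\|f_1\|_2\|f_2\|_2 .
\]
\end{theorem}

The same bound follows on $\Z$ for $\E_yg(x+y)h(x+y^2)$: take $f_1=g(x_1+x_2)1_{|x_2|\le L}$ and $f_2=h(x_1+x_2)1_{|x_1|\le L}$, and let $L\to\infty$.

We also use Weil's bound for mixed character sums in one variable, and two facts about functions on $\{\pm1\}^n$ \cite[Ch.~9 and \S4.4]{OD}. The first is Bonami's inequality
\begin{equation}\label{bonami}
\sum_T\vartheta^{|T|}\hat F(T)^2\le\|F\|_{1+\vartheta}^2\qquad(0\le\vartheta\le1).
\end{equation}
The second is a consequence of H\aa stad's switching lemma. For $z\ge1$, a product of $\{0,1\}$-valued functions of at most $k$ variables each has Fourier weight at most $e^{-z}$ above degree $Ckz$.

Several ideas below are adapted from elsewhere.
\begin{itemize}
\item Lemma \ref{level} is a crude form of the level-$d$ inequalities of Keller, Lifshitz and Marcus \cite{KLM} and of Green and Sawhney \cite{GS}.
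\item Lemma \ref{cover} is in the spirit of Bloom's theorem on large spectra \cite{Bl}. Its proof uses Razborov's argument \cite{Ra} for Bazzi's theorem.
\item The exponent $1/4$ in Lemma \ref{first}, and its derivation from one-variable Weil bounds, go back to Lewko \cite{Le}.
\item Conditioning a measure until it resembles a product is familiar from correlation rounding \cite{RT}.
\end{itemize}

\subsection{An outline of the argument}
This subsection is heuristic. Let $A$ have density $e^{-K}$. Theorem \ref{weyl} turns the count of configurations into a sum indexed by finite sets of primes. Each prime has an influence on $A$, the influences sum to about $K$, and the contribution of $p$ is damped by $p^{-1/4}$. One can neutralise a prime by passing to a progression and requiring $p\mid y$, and one can afford this about $\log N$ times. Neutralising all $p\le K^4$ suggests the exponent $1/4$. We gain on this in two ways.

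First, we neutralise every prime whose influence exceeds $\sigma\approx K/\log N$. We then show that the spectrum of one of the three functions is covered by a random set of about $K$ primes. On such a set a second function has total influence only $\sigma K$. This gain leads to the exponent $1/2$.

Second, we expand two of the functions about the product of their own marginals, rather than about a constant. The first-order effect of the primes then becomes a positive factor, which we divide out. What remains is of second order, and this takes us past $1/2$.

In place of a density increment iteration we minimise an entropy functional (\S\ref{regsec}). The spectral estimates occupy \S\ref{coversec} and \S\ref{spectrasec}, the local estimates \S\ref{localsec}, and the count \S\ref{countsec}.

\subsection{Notation}
\subsubsection{Standard conventions}
Norms, means and densities on finite cyclic groups refer to the uniform probability measure. Thus $\delta_a$ is the density of the point mass at $a$. We write $e_q(x)=e^{2\pi ix/q}$. A function has \emph{conductor} $q$ if all its frequencies have denominator exactly $q$. For densities $m,m'$ put $D(m\|m')=\E\,m\log(m/m')$ and $\tilde m=(1+m)/2$.

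\subsubsection{Local conventions}
Fix $0<\eta<10^{-5}$, on which implied constants may depend. Let $K$ be large and $\log N\ge K^{11/6+200\eta}$. The symbol $o(1)$ refers to $K\to\infty$ and is uniform in everything except $\eta$. Put
\[
\theta=(\log K)^{-2},\quad K_1=K\log^4K,\quad\sigma=K^{-5/6-100\eta},\quad\ang r=r^{\sigma K^\eta},
\]
\[
P_1=K^{4/3+20\eta},\quad P_2=K^{7/3+20\eta},\quad \log_2R_0=\lfloor K^{5/6}\rfloor,\quad\log_2Q=\lfloor K^{11/6+150\eta}\rfloor .
\]
A prime is \emph{tiny}, \emph{small}, \emph{medium} or \emph{large} according as it lies in $(1,K^{3/4}]$, $(K^{3/4},P_1]$, $(P_1,P_2]$ or $(P_2,\infty)$.

Let $q_p$ be the least power of $p$ that is at least $(Kp)^{100}$. Then $q_p\le p^{234}$ unless $p$ is tiny. A \emph{modulus} is a positive integer $r$ such that $p\mid r$ implies $q_p\mid r$. Let $W=\prod_{p\text{ tiny}}q_p$. Note that $W\le R_0$ and $\ang{R_0}\ll1$.

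The letter $T$ denotes a finite set of non-tiny primes. A subscript $T$ on a quantity indexed by primes denotes a product, as in $q_T=\prod_{p\in T}q_p$ and $p_T=\prod_{p\in T}p$. We often use that $(\log K)^{O(|T|)}=q_T^{o(1)}$. The operator $\E_p$ averages over the coordinate at $p$.

\section{Deducing the density bound}

Let $Y_0$ be the power of two with $N<Y_0^2\le4N$. A \emph{frame} consists of a modulus $d$, a power of two $Y\le Y_0$ with $dY_0/Y\le N^{1/100}$, and a progression $J\cap(a+d\Z)$, where $J$ is a dyadic interval of length $Y^2$. Write a point of the progression as
\[
x=a+dv,\qquad v=b+dn,\qquad0\le b<d,
\]
and let $t$ be the dyadic interval of length $Y$ containing $x$. Then $x+dy$ has $v$-coordinate $b+dn+y$, while $x+(dy)^2$ has coordinates $(b,n+y^2)$.

Let $\cF$, $\cG$, $\cH$ be the partitions of the frame according to $(t,b)$, to $t$, and to $b$. A probability measure $\PP$ on the frame has conditional densities
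\[
f(x)=\frac Y{d^2}\PP(x\mid t,b),\qquad g(x)=\frac Yd\PP(x\mid t),\qquad h(x)=\frac{Y^2}{d^2}\PP(x\mid b).
\]
Write $\PP_t=\PP(\cdot\mid t)$. For medium $p$, let $m_p^f$ be the density of $n\bmod q_p$ on an $\cF$-cell, and $m_p^g$ that of $v\bmod q_p$ on a $\cG$-cell. For other primes put $m_p^f=m^g_p=1$.

A \emph{refinement} $(r,R)$ is a modulus $r$ and a power of two $R$ with $rR\le Q^{1000}$. It splits the frame into frames with parameters $(dr,Y/R)$, whose cells form partitions $\cF^+$, $\cG^+$, $\cH^+$. The relative densities of the new cells in the old are
\[
\bar f=Rr^2\,\PP(\cF^+\mid\cF),\qquad\bar g=Rr\,\PP(\cG^+\mid\cG),\qquad\bar h=R^2r^2\,\PP(\cH^+\mid\cH).
\]
Let $m_p^{f+}$ be the density of $n\bmod q_p$ on an $\cF^+$-cell. We measure the movement of the marginals by
\[
\Delta^f=\sum_{p\text{ medium},\ p\nmid r}\pi_pD(\tilde m_p^{f+}\|\tilde m_p^f),\qquad
\pi_p=\begin{cases}\theta^2&p\mid d,\\K^{-1/2}&p\nmid d,\end{cases}
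\]
and define $\Delta^g$ likewise.

\begin{definition}[Regular measure]\label{regdef}
The measure $\PP$ is \emph{regular} if $dY_0/Y\le e^{K_1/\sigma}$ and the following holds. Certain intervals $t$, and certain cells $(t,b)$ inside them, are designated \emph{good}. There is a set $A^\circ$ of measure $1-o(1)$ contained in the support of $\PP$ and in the good $\cF$-cells. Moreover, for every refinement:
\begin{enumerate}[(i)]
\item On $A^\circ$ we have $f,g\le e^{K_1}$ and $h\le e^{K_1/\sigma}$.
\item On good cells $\bar f,\bar g\le(KrR)^{O(\theta)}$. If $R\ge R_0$, the good $\cF$-cells in a dyadic interval of length $Y^2/R$ have $\PP(\cdot\mid b)$-measure at most $R^{-1+o(1)}$, for each $b$.
\item On good cells, both $m=m^f$ and $m=m^g$ satisfy $m_p\le1.01$ and $\sum_p\|m_p-1\|_2^2\le K^{1+\eta}$. Also $\|m_p^g-1\|_2^2\le K^{-5/6}$, and $\|m^g_p-1\|_1\le K^{-5/6}$ if $p\mid d$.
\item Let $t$ be good and $u\mid(d,r)$, and let $\PP^*$ be $u$ times the restriction of $\PP_t$ to a class of $b$ modulo $u$. Then
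\[
\E^*1+\E^*\bar f^{\,1/(6\theta)}\ll\ang{rR},\qquad\PP^*(\Delta^f>2z)\ll\ang{rR}e^{-z}\quad(z\ge0).
\]
The same holds for $\bar g$ and $\Delta^g$ when $u=1$.
\item If $rR\le R_0^{O(1)}$, then $\E\log\bar f$ and $\E\log\bar g$ are $o(1)$.
\end{enumerate}
\end{definition}

The two main steps are proved in \S\ref{regsec} and \S\ref{countsec}.

\begin{lemma}[Regularisation]\label{regularise}
Every $A\subset\{1,\dots,N\}$ with $|A|\ge e^{-K}N$ supports a regular measure on some frame.
\end{lemma}

\begin{lemma}[Counting]\label{count}
The support of a regular measure contains a triple $x$, $x+y$, $x+y^2$ with $y\ge1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} given Lemmas \ref{regularise} and \ref{count}]
Define $K$ by $\log N=K^{11/6+200\eta}$. For large $N$ the lemmas give $|A|<e^{-K}N$. Now take $\eta$ small in terms of $\varepsilon$.
\end{proof}

\section{Covering the spectrum}\label{coversec}

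In this section $I$ is an interval of at least $N^{1/4}$ integers. For a random $X\in I$ put $X_p=X\bmod q_p$. Let the $X_p'$ be independent uniform residues and the $\xi_p$ independent uniform signs. Let $C_p=(X_p,X_p')$ if $\xi_p=1$, and $C_p=(X_p',X_p)$ otherwise, and write $\mathbf C_T=(C_p)_{p\in T}$. For a function $\psi$ modulo $q_T$, let $\partial\psi(\mathbf C_T)$ be the alternating sum of $\psi$ over the $2^{|T|}$ choices of one entry from each pair.

In the \emph{product model} the $X_p$ are independent and uniform, so that the signs are independent of the pairs.

\begin{lemma}[Moments of a sparse chaos]\label{chaos}
Let $T$ range over sets of size at most $k$. Let $\omega(T)\ge0$ satisfy $\sum_{T\subset V}\omega(T)\le1$ whenever $|V|\le\ell k$. Then for real $c(T)$,
\[
\E\Bigl(\sum_T\omega(T)c(T)\xi_T\Bigr)^{2\ell}\le\Bigl(3^k\sum_T\omega(T)c(T)^2\Bigr)^\ell .
\]
\end{lemma}

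\begin{proof}
Realise $\xi_p$ as the sign of the real part of a uniform point $z_p$ on the unit circle, so that $\E[z_p\mid\xi_p]=2\xi_p/\pi$. By Jensen's inequality we may replace $\xi_p$ by $\pi z_p/2$. Expand the $\ell$th power in monomials, which are orthonormal. The tuples $(T_1,\dots,T_\ell)$ producing a given monomial involve a fixed set of at most $\ell k$ primes, so their total weight $\sum\prod_i\omega(T_i)$ is at most $1$. Apply Cauchy--Schwarz to each coefficient and sum.
\end{proof}

\begin{lemma}[Level-$k$ inequality]\label{level}
Let $R\ge K$, and let $\ell\ge1$ be an integer with $\ell\log R\le K^{3/2}$. Given $\varphi:I\to[0,2e^{K_1}]$, suppose that the function $a\mapsto q_T\E_{x\in I}\varphi(x)1_{x\equiv a\ (q_T)}$ is at most $1$ whenever $q_T\le R$. Let $\varphi^T$ be its image under $\prod_{p\in T}(1-\E_p)$. Then
\[
\sum_{|T|=k,\ q_T\le R}\|\varphi^T\|_2^2\le R^{o(1)}e^{K_1/\ell}\ell^k .
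\]
\end{lemma}

\begin{proof}
Consider the same sum for the restriction of $\varphi$ to a class modulo $q_{T_0}$, with $T$ disjoint from $T_0$ and $q_{T_0\cup T}\le R$. Let $\Sigma_k$ be the largest such sum, and $\kappa=\max(1,\max_k\Sigma_k/\ell^k)$.

Take a restriction attaining $\Sigma_k$ and put $U=\sum_T\varphi^T$. By H\"older's inequality $\Sigma_k=\E\varphi U\ll e^{K_1/2\ell}\|U\|_{2\ell}$. Each term of $U^{2\ell}$ has period at most $R^{2\ell}$, so we may compute this moment in the product model, with error at most $1$.

In that model $U$ is the conditional expectation of $\sum_T\xi_T\partial\varphi^T$ given the $X_p$. Lemma \ref{chaos}, with constant weights, gives
\[
\E U^{2\ell}\le(3e\ell)^{k\ell}\,\E\mathcal N^\ell,\qquad\mathcal N=\sum_T(\partial\varphi^T)^2 .
\]
Condition on the pairs at any $\ell k$ primes. Fixing $j$ coordinates of $\varphi^T$ leaves a combination, with total weight $2^j$, of level-$(k-j)$ components of further restrictions. So the conditional mean of $\mathcal N$ is at most
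\[
16^k\sum_{j\le k}\binom{\ell k}j\Sigma_{k-j}\le C^k\ell^k\kappa .
\]
Expanding $\mathcal N^\ell$ one factor at a time gives $\E\mathcal N^\ell\le(C^k\ell^k\kappa)^\ell$. Since $k\le\log R/\log K$, we conclude that $\kappa\le R^{o(1)}e^{K_1/2\ell}\kappa^{1/2}$.
\end{proof}

For smaller moduli we can say where the spectrum lives.

\begin{lemma}[Covering]\label{cover}
Let $X\in I$ be random, and let $\phi:I\to\{0,1\}$ satisfy $\phi(x)\PP(X=x)\le2e^{2K_1}/|I|$. Put
\[
\beta(T)=\E\bigl(\E[\phi(X)\xi_T\mid\mathbf C_T]^2\bigr).
\]
There is a random set $V$ of at most $K_1$ primes, all at most $R_0$, such that $\beta(T)\le q_T^{o(1)}\PP(T\subset V)$ whenever $q_T\le R_0$.
\end{lemma}

\begin{proof}
It suffices to treat each range $R<q_T\le R^2$ with $R=K^{2^i}<R_0$, and to mix the resulting sets with weights $\gg(i+1)^{-2}$. By the minimax theorem it is enough to show that
\[
B:=\sum_T\omega(T)\beta(T)\le R^{o(1)}
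\]
whenever $\omega\ge0$ and $\sum_{T\subset V}\omega(T)\le1$ for all $|V|\le K_1$. Assume $B\ge1$. Let $\ell=\lceil K_1\log K/\log R\rceil$ and let $k$ be the largest $|T|$, so that $\ell k\le K_1$. Put
\[
c(T)=\E[\phi\xi_T\mid\mathbf C_T],\qquad U=\sum_T\omega(T)c(T)\xi_T,\qquad\mathcal N=\sum_T\omega(T)c(T)^2 .
\]

We have $\E(\phi U-\mathcal N/2)=B/2$ and $|U|,\mathcal N\le R^2$. So $\phi U\ge\mathcal N/2+B/4$ with probability $\gg R^{-2}$. Pigeonholing the dyadic size of $\mathcal N+B$ gives $Z\ge B$ such that, with probability at least $2R^{-3}$, we have $\phi=1$, $U\ge Z/8$ and $\mathcal N\le Z$. Keep the functions $c(T)$ fixed, but now let $X$ be uniform on $I$. Then
\begin{equation}\label{lower}
\E\,e^{-\ell\mathcal N/Z}U^{2\ell}\ge e^{-2K_1-\ell}R^{-3}(Z/8)^{2\ell}.
\end{equation}
In the product model the left side is at most $(3^kZ)^\ell$, by Lemma \ref{chaos} applied conditionally on the pairs. We claim that its value for uniform $X$ is larger by at most $2$. Granted this, \eqref{lower} gives $Z\le R^{o(1)}$, as required.

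To prove the claim, forbid each value of each $\mathbf C_T$ independently, with probability $1-\exp(-\ell\omega(T)c(T)^2/Z)$. Enumerate the sets $T$, and let $\chi_j$ indicate that the $j$th takes a forbidden value. Put $\Psi=\prod_j(1-\chi_j)$ and $\Psi_j=\prod_{i<j}(1-\chi_i)$. The mean of $\Psi$ over the choice of forbidden values is $e^{-\ell\mathcal N/Z}$, so we may work with a fixed $\Psi$.

Let $z=100\ell\log R$, and consider the class of primes with $2^i\le\log q_p<2^{i+1}$. Each $\chi_j$ involves at most $k_i=2^{1-i}\log R$ of them. Restrict each of these coordinates to two independent random values, and fix the others. This turns $\Psi_j$ into a function on a cube, to which the switching lemma applies. On average, the restriction thins the orthogonal decomposition of $\Psi_j$ by retaining each coordinate of the class with probability $1/2$. Hence the components of $\Psi_j$ involving more than $Ck_iz$ primes of the class have total weight $O(e^{-z})$.

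There are $O(\log K)$ classes. Deleting all such components gives an approximation $\Psi_j'$, each of whose components involves a set $T$ with $\log q_T\le K^{11/6+\eta}$.

Since $\Psi=1-\sum_j\chi_j\Psi_j$, put $\Psi'=1-\sum_j\chi_j\Psi_j'$. Then $\Psi'=1$ wherever $\Psi=1$, so $\Psi'^2=\Psi+(\Psi'-\Psi)^2\ge\Psi$. In the product model $\E(\Psi'-\Psi)^2U^{2\ell}\le1$. Finally, the terms of $\Psi'^2U^{2\ell}$ are $N^{o(1)}$ in number, size and period. So its means in the two models differ by at most $1$.
\end{proof}

\section{The regularisation lemma}\label{regsec}

For a probability measure on a frame define
\[
\cL(\PP)=\E\Bigl[\log f+\theta\log g+\sigma\log h-\sum_{p}\pi_p\bigl(D(\tilde m_p^f\|1)+D(\tilde m_p^g\|1)\bigr)\Bigr]+\theta\sigma\log\frac{dY_0}Y .
\]
Sums over $p$ in this section run over medium primes. Let $\PP$ minimise $\cL$ among all frames and all measures supported on $A$. The uniform measure on $A$ shows that $\cL(\PP)\le2K$.

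Relative entropy is superadditive over independent coordinates. So if $q_T\le N^{1/100}$, then $\E\sum_{p\in T}D(\tilde m_p^f\|1)\le\E\log f+1$, and likewise for $g$. The medium primes dividing $d$ form one such set $T$. The others can be split into at most $\theta K^{1/2}/4$ such sets. Hence every measure satisfies
\begin{equation}\label{coercive}
\cL\ge\E\bigl[\tfrac12\log f+\tfrac\theta2\log g+\sigma\log h\bigr]+\theta\sigma\log(dY_0/Y)-1 .
\end{equation}
The three logarithms have mean at least $-1$. In particular $dY_0/Y\le e^{K_1/\sigma}$ at the minimiser, so every refinement produces admissible frames.

Let $\QQ$ be absolutely continuous with respect to $\PP$, and fix a refinement. We use the following notation.
\begin{itemize}
\item $L_\cF$, $L_\cG$, $L_\cH$ are the relative entropies of $\QQ$ with respect to $\PP$, conditional on $\cF$, $\cG$, $\cH$.
\item $\mathsf f=\log(Rr^2)-\mathrm H_\QQ(\cF^+\mid\cF)\ge0$, where $\mathrm H$ is Shannon entropy. Define $\mathsf g,\mathsf h\ge0$ likewise.
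\item $\Delta\ge0$ is the $\QQ$-mean of $\Delta^f+\Delta^g$, with the refined marginals $m_p^{f+},m_p^{g+}$ computed from $\QQ$.
\item $\psi_p^f(x)=\frac12\log\tilde m_p^f(n)+\frac12\E_p\log\tilde m_p^f$, which is at most $\frac12\log\tilde m_p^f(n)$. Define $\psi_p^g$ likewise.
\end{itemize}

\begin{lemma}[Variational inequality]
We have
\begin{equation}\label{master}
\mathsf f+\theta\mathsf g+\sigma\mathsf h+\Delta-\E_\QQ\sum_{p\mid r}\pi_p(\psi_p^f+\psi_p^g)\le L_\cF+\theta L_\cG+\sigma L_\cH+\theta\sigma\log(rR).
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal I=\log f+\theta\log g+\sigma\log h-\sum_p\pi_p(\psi_p^f+\psi^g_p)+\theta\sigma\log(dY_0/Y)$. For any density $m'$ we have $D(\tilde m'\|1)=\E_p\,m'\psi_p+D(\tilde m'\|\tilde m_p)$. So for the trivial refinement,
\begin{equation}\label{identity}
\cL(\QQ)=\E_\QQ\mathcal I+L_\cF+\theta L_\cG+\sigma L_\cH-\Delta .
\end{equation}
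The last four terms vanish to second order at $\QQ=\PP$. Minimality therefore forces $\mathcal I=\cL(\PP)$ throughout the support of $\PP$.

For a general refinement, condition $\QQ$ on each new frame and average the values of $\cL$. The result is at least $\cL(\PP)$. Compared with \eqref{identity}, the three entropy terms fall by $\mathsf f$, $\theta\mathsf g$ and $\sigma\mathsf h$, and the cost of the frame rises by $\theta\sigma\log(rR)$. At $p\nmid r$ the new coordinates are relabellings of the old, so the formula for $D(\tilde m'\|1)$ applies. At $p\mid r$ we discard the new divergences, which are nonnegative. This gives \eqref{master}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{regularise}]
We show that $\PP$ is regular.

\emph{Pointwise bounds.} Let $\QQ$ be $\PP$ conditioned on $f>e^{K_1}$, or on $g>e^{K_1}$. Then \eqref{coercive} and \eqref{identity} show that the event has probability at most $e^{-K}$. By \eqref{coercive} and Markov's inequality, $h\le e^{K_1/\sigma}$ with probability $1-o(1)$.

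Taking $\QQ=\PP$ and $r=1$ in \eqref{master} gives $\E\log\bar h\le\theta\log R$. Apply Markov's inequality at the $O(\log K)$ scales $R=R_0^{2^j}\le Q^{1000}$. With probability $1-o(1)$, the cell $(t,b)$ satisfies
\begin{equation}\label{realspread}
\log\bar h\le\theta^{1/4}\log R\quad\text{at all these scales}.
\end{equation}

\emph{Passing to a single interval.} Consider, for $\QQ$ absolutely continuous with respect to $\PP_t$ and with relative entropy $L$, the inequality
\begin{equation}\label{pert}
\mathsf f+\theta\mathsf g+\Delta-\E_\QQ\sum_{p\mid r}\pi_p(\psi_p^f+\psi_p^g)\le L_\cF+(\theta+\sigma)L+5\sigma\log(KrR).
\end{equation}
Fix $(r,R)$, and let $\mathcal T$ be the set of $t$ for which some $\QQ$ violates it. Mix the violating measures according to $\PP(t\mid\mathcal T)$. The mixture has $L_\cH\le L_\cG+\log(1/\PP(\mathcal T))$, so \eqref{master} gives $\PP(\mathcal T)\le(KrR)^{-4}$.

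Call $t$ good if \eqref{pert} holds for all refinements and all $\QQ$, and $\PP_t(g>e^{K_1})\le e^{-K/2}$. This has probability $1-o(1)$. Fix a good $t$.

\emph{The terms $\psi_p$.} By the Gibbs variational principle, the terms $\psi_p^f$ in \eqref{pert} contribute at most $\theta^2\mathsf f$. So do the terms $\psi_p^g$ with $p\nmid d$, since on an $\cF$-cell $v\bmod q_p$ is a relabelling of $n\bmod q_p$.

For medium $p\mid d$, take $r=q_p$ and $R=1$, and condition on $v\equiv a\pmod{q_p}$, where $m:=m_p^g(a)\ge1$. Then $L_\cF=0$, $\mathsf g=\log q_p$ and $L=\log(q_p/m)$. So
\begin{equation}\label{sup}
(\theta-\theta^2)\log m\le6\sigma\log(Kq_p).
\end{equation}
Hence the remaining terms $\psi_p^g$ contribute at most $\sigma\log r$, and
\begin{equation}\label{clean}
(1-2\theta^2)\mathsf f+\theta\mathsf g+\Delta\le L_\cF+(\theta+\sigma)L+6\sigma\log(KrR).
\end{equation}

\emph{Property (iv).} Put $\Sigma=7\sigma\theta^{-1}\log(KrR)$. Conditioning on a class of $b$ modulo $u$ gives $L_\cF=0$ and $\mathsf g\ge\log u$. So \eqref{clean} shows that $\PP^*$ has mass at most $e^\Sigma$.

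Next condition on a union of $\cF^+$-cells in this class, of $\PP^*$-measure $e^{\Sigma-z}$. Then $L=\log u+z-\Sigma$, $L_\cF\le z$ and $\mathsf f-L_\cF=\E_\QQ\log\bar f$. Now \eqref{clean} gives $\E_\QQ\log\bar f\le3\theta z$ and $\Delta\le2z$. Therefore
\begin{equation}\label{tails}
\PP^*(\bar f>e^{3\theta z})\le e^{\Sigma-z},\qquad\PP^*(\Delta^f>2z)\le e^{\Sigma-z}.
\end{equation}
Unions of $\cG^+$-cells give the same bound for $\Delta^g$.

Each value of $\bar g$ is the density of a class of $b$ modulo $(d,r)$, which is at most $e^\Sigma$, times an average of values of $\bar f$. Jensen's inequality gives $\E_t\bar g^k\le e^{k\Sigma}\E_t\bar f^k$. This proves (iv).

\emph{The remaining properties.} The moment bound gives $\bar g\le(KrR)^{O(\theta)}$, and in particular $m^g_p\le1+o(1)$. Call $(t,b)$ good if $t$ is good, \eqref{realspread} holds, and
\[
\PP(f>e^{K_1}\mid t,b)\le e^{-K/2},\qquad m_p^f\le1.01\ \text{ for all }p,\qquad\bar f\le(KrR)^{20\theta}\ \text{ for all }(r,R).
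\]
A subcell with $\bar f\ge1$ carries at least $1/(Rr^2)$ of its cell. So \eqref{tails} and a union bound show that good cells have probability $1-o(1)$.

Let $A^\circ$ consist of the points of the support that lie in good cells and satisfy (i). Property (ii) follows from the above and \eqref{realspread}. The sum in (iii) is bounded by Lemma \ref{level} with $k=1$, $R=K^{O(1)}$ and $\ell=\lceil K_1\rceil$, since the points violating the pointwise bound have mass at most $e^{-K/2}$. The $L^2$ bound on $m_p^g-1$ comes from \eqref{clean} with $\QQ=\PP_t$ and $r=q_p$, and the $L^1$ bound from \eqref{sup}. Finally (v) follows from \eqref{master} with $\QQ=\PP$, where the terms $\psi_p$ contribute at most $\theta^2(\mathsf f+\mathsf g)$.
\end{proof}

\section{Weighted spectral estimates}\label{spectrasec}

From now on $\PP$ is regular and $\phi=1_{A^\circ}$. Define weights
\begin{align*}
\epsilon_p&=p^{-1/2}+K^{-5/6}1[p\text{ medium},\ p\mid d],&\rho_p&=K^{1/6}\epsilon_pp^\eta,\\
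\nu_p&=K^{-1/6}(p^{-1/2}+K^{-5/6})p^{-\eta},&\lambda_p&=(\rho_p\nu_p)^{1/2}.
\end{align*}
Since $d$ has at most $K_1/\sigma$ prime factors, we have
\begin{equation}\label{lambda}
p^{-1/2}\le\lambda_p\ll p^{-1/4},\qquad\sum_{p\text{ medium}}\lambda_p^2\le K^{1/2}.
\end{equation}

Rescale $t$ to $[0,1)$. At \emph{resolution} $R$, the \emph{profile} $f^\circ_{t,b}(x)$ assigns to a class $n_0\bmod q$ the value
\[
Rq\,\PP\bigl(A^\circ\cap\{n\equiv n_0\ (q)\}\cap I_x\bigm|t,b\bigr),
\]
where $I_x$ is the dyadic interval of length $1/R$ containing $x$. Define $g_t^\circ$ in the same way using $v$, and $h_b^\circ$ using $n$ and the rescaling of $J$. Profiles vanish outside $[0,1)$.

Fix a modulus $s$, and consider only sets $T$ of primes not dividing $s$. The following quantities are squared $L^2$-norms of profiles, reduced modulo $\mathrm{lcm}(W,s)q_T$ and then transformed.
\begin{itemize}
\item $F(T_1,T_3)$, where $T=T_1\sqcup T_3$: apply $1-\E_p$ to $f^\circ_{t,b}(x)$ for $p\in T_1$, and $1-m_p^f\E_p$ for $p\in T_3$.
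\item $G(T)$: apply $1-m_p^g\E_p$ to $g_t^\circ(x)$ for $p\in T$.
\item $H_0(T)$: apply $1-\E_p$ for $p\in T$ to $f^\circ_{t',b}$ at resolution $1$.
\end{itemize}
Finally put
\[
H(T)=\sum_{T'\subset T,\ T'\text{ medium}}\lambda_{T'}^2H_0(T\setminus T').
\]

We begin with some common preparation. Fix a good $t$ and a refinement with $rR\le Q^3$. Let $\cB$ be an $\cF^+$-cell; everything holds equally for $\cG^+$-cells. Let $Z_1(\cB)$ be the largest value of $r'^{-30\theta}\bar f$ on a subcell of $\cB$ in a refinement $(rr',R)$ with $r'\le R_0$. Bounding the maximum by a sum and using (iv), we get
\begin{equation}\label{Z1}
\E^*Z_1^{1/(6\theta)}\ll\sum_{r'}r'^{2-5}\ang{rr'R}\ll\ang{rR}.
\end{equation}

Write $X_p=n\bmod q_p$. For $q_T\le R_0$ coprime to $r$, put
\[
M^T=\E\Bigl[\phi\bigotimes_{p\in T}(\delta_{X_p}-m_p)\Bigm|\cB\Bigr].
\]
Form pairs and signs as in \S\ref{coversec}, with one change at medium primes. There, $X_p$ is first replaced with probability $1/2$ by a uniform residue, giving $\tilde X_p$, and $X_p'$ has density $\tilde m_p$. Define $\beta(T)$ conditionally on $\cB$.

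For any test function $\psi$, we have $|\E\,M^T\psi|\le2^{|T|}\bigl|\E[\phi\,\xi_T\,\partial\psi(\mathbf C_T)\mid\cB]\bigr|$. Each of the $2^{|T|}$ points occurring in $\partial\psi$ has density at most $2^{|T|}q_T^{30\theta}Z_1/\bar f$. So Cauchy--Schwarz gives
\begin{equation}\label{boolean}
\bar f\,\|M^T\|_2^2\le q_T^{o(1)}Z_1\beta(T).
\end{equation}
This also holds with every $m_p$ replaced by $1$ and the pairs unchanged.

For unchanged pairs there is a random set $V$, with $|V|\le K_1$, such that
\begin{equation}\label{cellcover}
\beta(T)\le q_T^{o(1)}Z_2\,\PP(T\subset V\mid\cB),\qquad Z_2=1+R_01[\bar f<e^{-K_1}].
\end{equation}
Indeed, if $\bar f\ge e^{-K_1}$ this is Lemma \ref{cover}. Otherwise take $V$ to be a uniformly random $T$. Note that $\E[Z_2^2\mid t,b]\ll1$.

\begin{lemma}[Covering with free indices]\label{Hlemma}
Let $s\le R_0$. To each $(t',b)$ one can attach a random pair $(Z,V)$ with $Z\ge0$, $|V|\le2K_1$ and $\E_\PP Z\ll\ang s^{O(1)}$, such that for all $T_1$,
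\[
\hat H(T_1):=\sum_{T}\nu_Tp_T^{\eta/4}H(T_1\sqcup T)\ll q_{T_1}^{o(1)}\,\E[Z1_{T_1\subset V}\mid t',b].
\]
The sum is over $q_{T_1\sqcup T}\le R_0$.
\end{lemma}

\begin{proof}
We may assume $t'$ is good. First consider $H_0$ in place of $H$. Let $S$ contain each non-tiny $p\le K^{5/3}$ independently with probability $\nu_pp^{\eta/4}$, and refine by $r=Wsq_S$. The probabilities sum to $O(K^{2/3})$, so $\E\ang r^{O(1)}\ll\ang s^{O(1)}$.

The set $S$ avoids $T_1$ with probability at least $2^{-|T_1|}$. By orthogonality at the primes of $S$, the sum is at most
\[
2^{|T_1|}\,\E\Bigl[1_{S\cap T_1=\emptyset}\,\bar f\sum_{T\subset(K^{5/3},\infty)}\nu_Tp_T^{\eta/4}\|M^{T_1\sqcup T}\|_2^2\Bigm|t',b\Bigr],
\]
where all $m_p=1$. Apply \eqref{boolean} and \eqref{cellcover}. For $p>K^{5/3}$ we have $\nu_pp^{\eta/2}\le1/K_1$, so the sum over $T\subset V$ is $O(1)$. This proves the bound with $Z=Z_1Z_2$.

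To pass to $H$, note that $\sum_{p\text{ medium}}\nu_pp^{\eta/4}\lambda_p^2\ll1$, which accounts for the primes of $T'$ outside $T_1$. For those in $T_1$, adjoin to $V$ a set containing each medium $p$ independently with probability $\lambda_p^2$. Discard this set if it has more than $K$ elements; by \eqref{lambda} that costs a factor at most $2$.
\end{proof}

The next lemma is the second-order estimate. The weights $\rho_p$ at medium primes are far larger than Lemma \ref{level} would allow.

\begin{lemma}[Centred spectra]\label{centred}
Let $t$ be good, let $s\le R_0$, and let the resolution be $R\le R_0^{O(1)}$. Let $r\le Q$ be a modulus divisible by $W$ and $s$, and let $\PP^*$ be as in (iv). Then
\[
\E^*\int\sum_{T_1\subset\{p\mid r\}}\ \sum_{q_{T_3}\le R_0}2^{-|T_1|}\rho_{T_3}p_{T_3}^{\eta/2}F(T_1,T_3)\,dx\ll\ang r^{O(1)},
\]
and
\[
\int\sum_{q_T\le R_0}\rho_Tp_T^{\eta/2}G(T)\,dx\ll\ang s^{O(1)}.
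\]
\end{lemma}

\begin{proof}
We prove the first bound. The second is the same argument with $u=1$ and $r=Ws$.

\emph{Step 1: small primes and primes dividing $r$.} Multiply $r$ by $q_p$ with probability $4\rho_pp^{\eta/2}$, independently for each small $p$. These probabilities sum to $O(K^{5/6+13\eta})$, so on average $\ang r^{O(1)}$ changes by a bounded factor.

At the non-tiny primes dividing $r$, tensor the inequality of quadratic forms
\[
|\E\varphi|^2+\tfrac12\|\varphi-\E\varphi\|_2^2+\rho\|\varphi-m\E\varphi\|_2^2\le(1+2\rho\|m-1\|_2^2)\|\varphi\|_2^2\qquad(\rho\le\tfrac14).
\]
Only medium primes contribute to the product $Z_3$ of the factors on the right. On good cells $\|m_p-1\|_2^2\ll D(m_p\|1)$, so superadditivity and Jensen's inequality give $Z_3\le\E[\bar f\mid t,b]$. On other cells put $Z_3=0$. By \eqref{boolean} it remains to bound
\begin{equation}\label{remain}
\E^*Z_1Z_3\sum_{T,T'}\rho_{T\cup T'}\,p_{T\cup T'}^{\eta/2+o(1)}\beta(T\cup T'),
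\end{equation}
where $T$ consists of medium primes and $T'$ of large primes, none dividing $r$.

\emph{Step 2: a random sample of medium primes is nearly independent.} Divide the medium primes not dividing $r$ into $j_0\ll\log K$ classes. Those not dividing $d$ come first, in increasing dyadic ranges, and those dividing $d$ form the last class. During the $j$th unit of time, each prime of the $j$th class is selected at rate $\rho_pp^\eta$, if not already selected. Stop if $K^{3/2}$ primes have been chosen.

Let $S(\tau)$ be the set selected by time $\tau$, and $S$ the final set. Let $\mathsf L(\tau)$ be the density of $(\tilde X_p)_{p\in S(\tau)}$ given $\cB$, divided by $\prod\tilde m_p$, at the observed values. Let $\mathsf L$ be its final value. We claim that
\begin{equation}\label{herbst}
\E^*\mathsf L^a\ll\ang r\qquad(0\le a\le2\theta^2).
\end{equation}

For densities $m,m'$ with values in $[1/2,q_p]$ we have $\E\,m'(m'/m)^{2a}\le1+D(m'\|m)$, because $a\log q_p=o(1)$. Let $\kappa_j$ be the largest value of $\rho_pp^\eta/\pi_p$ in the $j$th class. Let $\Delta(\tau)$ be $\Delta^f$ for the refinement $(rq_{S(\tau)},R)$. By convexity of $D$, the process $\mathsf L(\tau)^{2a}$ has relative drift at most
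\[
\gamma(\tau)=\kappa_j\E[\Delta(\tau)\mid\cB,\text{ observations up to time }\tau].
\]
So $\mathsf L^{2a}\exp(-\int\gamma)$ is a supermartingale. Cauchy--Schwarz and Jensen's inequality give
\[
(\E^*\mathsf L^a)^2\ll\ang r\sup_\tau\E^*\exp(j_0\kappa_j\Delta(\tau)).
\]
If $j_0\kappa_j\le1/4$, then (iv) bounds the last expectation by
\[
O(\ang r)\,\E\ang{q_{S(\tau)}}^{2j_0\kappa_j}\ll\ang r\exp(\sigma K^{2\eta}\kappa_jn_j),
\]
where $n_j$ is the total rate of the first $j$ classes.

For a dyadic class $p\asymp P$ we have $\kappa_j\ll K^{2/3}P^{-1/2+2\eta}\ll K^{-7\eta}$ and $n_j\ll K^{1/6}P^{1/2+2\eta}$. For the last class $\kappa_j\le K^{-1/2}$ and $n_j\le K^{4/3+16\eta}$. In every case $\kappa_jn_j\le K^{5/6+16\eta}$, which proves \eqref{herbst}.

\emph{Step 3: hypercontractivity.} We have $\PP(T\subset S)\gg2^{-|T|}\rho_Tp_T^\eta$ for $q_T\le R_0$. So in \eqref{remain} we may replace the weight on $T$ by $\vartheta^{|T|}1_{T\subset S}$, where $\vartheta=\theta^3$.

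Fix $T'$, and put $\mathcal A=(\cB,\mathbf C_S,\mathbf C_{T'})$. Let $\mathsf p$ be the density of the signs $(\xi_p)_{p\in S}$ given $\mathcal A$. Let $\mathsf b$ be the expectation of $\phi\xi_{T'}$ given these signs and $\mathcal A$. Conditioning on $\mathcal A$ only increases $\beta(T\cup T')$. By \eqref{bonami} and Jensen's inequality,
\[
\sum_{T\subset S}\vartheta^{|T|}\E[\phi\xi_T\xi_{T'}\mid\mathcal A]^2\le\|\mathsf{pb}\|_{1+\vartheta}^2\le\E[\mathsf p^{2\vartheta/(1+\vartheta)}\mathsf b^2\mid\mathcal A].
\]

Compare the true law with the one in which the $\tilde X_p$ are independent with densities $\tilde m_p$ and $\mathbf C_{T'}$ is uniform. The joint likelihood ratio is at most $q_{T'}^2\mathsf L$. The density $\mathsf p$ is this ratio divided by the likelihood ratio of $\mathcal A$, whose reciprocal has mean at most $1$. Hence \eqref{herbst} and Cauchy--Schwarz give $\E^*\mathsf p^a\ll q_{T'}^{2a}\ang r$ for $a\le\theta^2$.

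Put $Z=Z_1Z_3\mathsf p^{2\vartheta/(1+\vartheta)}$. By H\"older's inequality, \eqref{Z1} and (iv), we have $\E^*Z^{1/(20\theta)}\ll q_{T'}^{o(1)}\ang r$. Splitting at $Z=q_{T'}^{100\theta}$ gives
\[
\E^*Z\mathsf b^2\ll q_{T'}^{o(1)}\E^*\mathsf b^2+q_{T'}^{-2}\ang r .
\]
The second term is summable over $T'$. By Jensen's inequality, $\E^*\mathsf b^2$ is at most the mean of $\beta(T')$ over the cells of the refinement $(rq_S,R)$. For large primes $\rho_pp^\eta\le1/K_1$, so \eqref{cellcover} bounds the weighted sum of the first terms by $O(\ang r)$.
\end{proof}

\section{Local estimates}\label{localsec}

For periodic functions define
\[
\Gamma_b(f,h)(v)=\E_nf(n)h\bigl(n+(v-b-dn)^2\bigr),\qquad\Lambda_b(f,g,h)=\E\,g\,\Gamma_b(f,h).
\]
Thus $\Lambda_b$ averages $f(n)g(b+dn+y)h(n+y^2)$. Both factor as tensor products over the primes. Since $n$ is independent of each of the other two arguments, Cauchy--Schwarz gives
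\begin{equation}\label{trivial}
\|\Gamma_b(f,h)\|_2\le\|f\|_2\|h\|_2 .
\end{equation}
If $h$ has conductor $q$, then $\Lambda_b$ sees only the reductions of $f$ and $g$ modulo $q$.

\begin{lemma}[First digits at primes not dividing $d$]\label{first}
Let $q$ be squarefree and coprime to $2d$, and let $h$ have conductor $q$. Then $\|\Gamma_b(f,h)\|_2\le\prod_{p\mid q}(Cp^{-1/4})\,\|f\|_2\|h\|_2$.
\end{lemma}

\begin{proof}
An affine change of variables reduces us to $d=1$ and $b=0$. Evaluate the Gauss sums, and absorb their unimodular factors into $\hat h$. Parseval's identity gives
\[
\|\Gamma\|_2^2=\frac1q\sum_k\sum_{\alpha,\zeta}\hat f(\alpha)\overline{\hat f(\alpha-k)}\,\hat h(\zeta)\overline{\hat h(\zeta+k)}\;e_q\Bigl(\frac{-k(\alpha+\zeta)^2}{4\zeta(\zeta+k)}\Bigr).
\]
The kernel depends only on $\alpha$ and $\zeta$ modulo $q'=q/(k,q)$. We claim that its operator norm modulo $q'$ is at most $\prod_{p\mid q'}Cp^{1/2}$. Granted this, Cauchy--Schwarz bounds the terms with a given $q'$ by $q^{-1}\prod_{p\mid q'}(Cp^{1/2})\|f\|_2^2\|h\|_2^2$, which suffices.

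For the claim we may take $q'=p$. After a translation the kernel is
\[
\mathsf M(u,\alpha)=e_p\bigl(c_u(\alpha+u)^2\bigr),\qquad c_u=-k/(4u^2-k^2).
\]
The row $u=0$ has norm $\sqrt p$. Let $\chi$ be the quadratic character, and take nonzero $u\ne u'$. The entry $\mathsf{MM}^*(u,u')$ vanishes if $u'=-u$. Otherwise it is a fixed constant of modulus $\sqrt p$ times
\[
\chi(c_u)\chi(c_{u'})\,\chi(z^2-1)\,e_p\Bigl(-\frac k4\cdot\frac{z-1}{z+1}\Bigr),\qquad z=u/u'.
\]
Apart from the first two signs, this is a submatrix of a convolution on $\mathbb F_p^\times$. Its eigenvalues are mixed character sums whose phase has a simple pole, so they are $O(\sqrt p)$ by Weil's bound. Thus $\|\mathsf{MM}^*\|\ll p$.
\end{proof}

At primes dividing $d$ there is no such bound for fixed $b$, and we must compare two values $b,b'$. For bilinear maps $\Gamma,\Gamma'$ into a Hilbert space, let $[\Gamma,\Gamma']$ be the norm of the four-variable form $\ang{\Gamma(f,h),\Gamma'(f',h')}$. Say that a pair of maps $\Gamma_b,\Gamma_{b'}$ has \emph{stable bound} $\mathsf k$ if
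\[
[\Gamma\otimes\Gamma_b,\Gamma'\otimes\Gamma_{b'}]\le\mathsf k\,[\Gamma,\Gamma']\quad\text{for all }\Gamma,\Gamma'.
\]
Applying \eqref{trivial} to the pointwise norms of vector-valued functions shows that $1$ is always a stable bound.

\begin{lemma}[Other digits]\label{other}
Restrict $h$ to have conductor $p^j$.
\begin{enumerate}[(a)]
\item If $p$ is odd, and $j\ge2$ or $p\mid d$, then $3p^{-1/2}+1_{p\mid(d,b-b')}$ is a stable bound.
\item If $j\ge2$ and $P=p^{\lfloor j/2\rfloor}$, then $5(d,b-b',P)^{2/3}P^{-1/3}$ is a stable bound.
\end{enumerate}
\end{lemma}

\begin{proof}
The arguments use only orthogonal decompositions and absolute values, so they apply to vector-valued functions and give stable bounds.

If $j=1$ and $p\mid d$, then $\Gamma_b=\sum_{\zeta\ne0}\hat f(-\zeta)\hat h(\zeta)e_p(\zeta(v-b)^2)$. For $b\not\equiv b'$, two such phases have inner product at most $p^{-1/2}$, and (a) follows.

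Now let $j\ge2$ and $P=p^i$ with $1\le i\le j/2$. Split $f$ into orthogonal pieces indexed by $(n,\alpha)$ modulo $P$. The piece is supported on the class $n$, and is multiplied by $e_P(\alpha)$ under translation by $p^j/P$. Split $h$ likewise, by $(z,\zeta)$ with $\zeta$ a unit. Also fix $y=v-b-dn$ modulo $P$.

Translating by $p^j/P$ shows that the resulting piece of $\Gamma_b$ vanishes unless
\[
z\equiv n+y^2,\qquad\alpha+\zeta\equiv2d\zeta y\pmod P .
\]
That piece itself has index $(b+dn+y,\,2\zeta y)$. As in \eqref{trivial}, its norm is at most $P^{-1/2}$ times the product of the norms of the two input pieces. Pieces of $\Gamma_b$ and $\Gamma_{b'}$ are orthogonal unless their indices agree.

Fix $(n,\alpha)$ and $(z',\zeta')$. In a pair of pieces with equal indices, $y'$ then determines all the other variables, and satisfies
\[
2(2d\zeta'y'-\alpha)(w+y'-dy'^2)\equiv2\zeta'y'\pmod P,\qquad w=b'-b+d(z'-n).
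\]
Suppose this cubic always has at most $n_0$ roots. The same count holds with primed and unprimed variables exchanged. Cauchy--Schwarz, pairing $f$ with $h'$ and $h$ with $f'$, then gives the stable bound $n_0/P$.

The leading coefficient is $-4d^2\zeta'$. The constant term is $-2\alpha w$, and $\alpha$ is a unit if $p\mid d$. So the greatest common divisor of $P$ and the coefficients divides $4(d,b-b',P)^2$. Taking $P=p$ gives (a). For (b), Lagrange interpolation shows that the roots modulo $p^a$ of a primitive cubic lie in at most three classes modulo $p^{\lceil a/3\rceil}$.
\end{proof}

For the real variable we use the weight $w(y)=2^{-j}$ on $(2^{-j-1},2^{-j}]$ for $0\le j\le K$, and $w=0$ elsewhere. On its support $y\le w(y)\le2y$.

\begin{lemma}[Real digits]\label{real}
Let $F_t,G_t,H$ be $1$-bounded, supported on $[0,1)$, and constant on dyadic intervals of length $1/R$. Suppose that one of the three has mean zero on every dyadic interval of length $2/R$. Let $\mu$ be a measure on $[0,1)$ giving mass at most $MR^{-2}$ to each dyadic interval of length $R^{-2}$. Then, for an absolute $c>0$,
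\[
\int\Bigl|\iint w(y)F_t(x)G_t(x+y)H(t+y^2)\,dx\,dy\Bigr|\,d\mu(t)\ll MR^{-c}.
\]
\end{lemma}

\begin{proof}
Moving $t$ by $R^{-2}$ inside $H$ changes the inner integral by $O(1/R)$. Choosing the worst $F_t,G_t$ in each interval of length $R^{-2}$, we may therefore replace $\mu$ by $M\,dt$.

The part of the mean-zero function at frequencies below $\sqrt R$ has $L^2$-norm $O(R^{-1/2})$, so we may delete it. If that function is $F_t$, Plancherel's theorem then lets us delete the low frequencies of $G_t$. Now apply Theorem \ref{weyl} to $f_1(x,t)=G_t(x)$ and $f_2(x,t)=H(t)1_{[0,1]}(x)$. The range $y\asymp2^{-j}$ contributes $O(4^{-j}\min(1,4^j/\sqrt R)^c)$.
\end{proof}

\section{The counting lemma}\label{countsec}

We now prove Lemma \ref{count}. Suppose, for a contradiction, that the support of $\PP$ contains no configuration.

\subsection{Passing to major arcs}
For a good cell $(t,b)$ and a medium prime $p$, define
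\[
\Theta_p(z)=\E_y\,m_p^f(z-y^2)\,m_p^g\bigl(b+d(z-y^2)+y\bigr).
\]
Put $\Theta_p=1$ at other primes, and $\Theta=\prod_p\Theta_p$. This is the first-order factor that we divide out: it satisfies $\Lambda_b(m_p^f,m_p^g,h/\Theta_p)=\E h$.

Each of the maps $y\mapsto y^2$ and $y\mapsto y-dy^2$ is at most two-to-one away from one class modulo $p$. So by (iii),
\[
\|\Theta_p-1\|_\infty\le3\|m_p^f-1\|_1+2\|m_p^g-1\|_1+3/p\le\tfrac12,\qquad\sum_p\|\Theta_p^{-1}-1\|_\infty\le K^{1.7}.
\]

Let $f^\flat$ be the profile $f^\circ$ at resolution $Q^{100}$, truncated to frequencies with denominator at most $Q^3$. Let $g^\flat$ and $h^\flat$ be the profiles at resolution $Q^{10}$, truncated to denominators at most $Q$. By the large sieve, $f^\flat(x)$ and $g^\flat(x)$ have $L^2$-norm $O(e^{K_1})$. Inside $h$, the symbol $t$ denotes the position of that interval in the rescaled $J$.

\begin{lemma}[Transference]\label{transfer}
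We have
\begin{equation}\label{vanish}
\E_{t,b}\iint w(y)\,\Lambda_b\bigl(f^\flat_{t,b}(x),\,g^\flat_t(x+y),\,h_b^\flat(t+y^2)/\Theta\bigr)\,dx\,dy=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Expand $1/\Theta=\prod_p(1+(\Theta_p^{-1}-1))$, and let $\Omega$ be the sum of the terms of degree at most $K^{7/4}$. Then $\|\Omega-1/\Theta\|_\infty\le e^{-K^{7/4}}$. As $(t,b)$ varies, the frequencies of $\Omega$ are $Q^{o(1)}$ in number, denominator and amplitude. By assumption
\[
\sum_x\phi(x)\PP(x)\,\frac dY\sum_{y\ge1}w(dy/Y)\,\Omega(n+y^2)\,(\phi g1_t)(x+dy)\,(\phi h)(x+d^2y^2)=0 .
\]
Treating alternate intervals $t$ separately makes the middle factor a single function on $\Z$.

Regard $g^\flat$ and $h^\flat$ as functions on $\Z$. The differences $\phi g-g^\flat$ and $\phi h-h^\flat$ are orthogonal, up to $N^{-1/10}$, to each character with denominator at most $Q$ on each interval of relative length $Q^{-10}$. So their projections to the arcs of widths $Q/Y$ and $Q/Y^2$ about these rationals have $\ell^2$-norm $O(Y/Q)$.

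Expand $\Omega$, and the condition that the step is divisible by $d$, in characters. This modulates the two functions by rationals with denominator $Q^{o(1)}$. Apply Theorem \ref{weyl} with $B=Q^{1/2}$. By (i) all losses are $Q^{o(1)}$, so we may replace $\phi g$ and $\phi h$ by $g^\flat$ and $h^\flat$ with error $o(1)$.

Now the sum over $y$ equals the corresponding integral up to $N^{-1/10}$. The result is a trigonometric polynomial in $n$ with denominators at most $Q^3$, whose coefficients are $Q^{20}$-Lipschitz in the rescaled position. Averaging over $x$ gives \eqref{vanish} with $\Omega$ in place of $1/\Theta$.

Finally, $h^\flat$ is a mixture of truncated profiles of $\cF$-cells, each of norm $O(e^{K_1})$. So by \eqref{trivial}, restoring $1/\Theta$ costs $O(e^{3K_1-K^{7/4}})$.
\end{proof}

\subsection{The expansion}
At each prime, split off from $h$ its parts of conductor $p^j>q_p$. At a non-tiny prime, write $h'=(1-\E_p)(h/\Theta_p)$ for what remains. Since the arguments of $f$ and $g$ are independent,
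\begin{align*}
\Lambda_b(f,g,h/\Theta_p)=\E f\,\E g\,\E h&+\Lambda_b(f-\E f,\ g-m_p^g\E g,\ h')\tag{I}\\
&+\E f\cdot\Lambda_b(1,\ g-m_p^g\E g,\ h')\tag{II}\\
&+\E g\cdot\Lambda_b(f-m_p^f\E f,\ m_p^g,\ h').\tag{III}
\end{align*}
We further split the second summand, of type I, according to the $O(1)$ possible conductors of $h'$.

By the Gauss sum bound, the bilinear form in (II) has norm at most $p^{-1/2}$. The form in (III) has norm $O(\lambda_p)$. Indeed, the constant part of $m^g_p$ contributes $p^{-1/2}$. If $p\mid d$, the rest contributes at most $\|m_p^g-1\|_1$. If $p\nmid d$, it contributes $O(p^{-1/4}\|m^g_p-1\|_2)$ by Lemmas \ref{first} and \ref{other}. Now use (iii).

The same two bounds give $\|\Theta_p^{-1}-1\|_2\ll\lambda_p$. Hence dividing by $\Theta_p$ at the primes in question turns $H_0(T)$ into at most $C^{|T|}s^{o(1)}H(T)$.

Multiplying out writes \eqref{vanish} as a finite sum of \emph{terms} $\E_t\Lambda_\tau(t)$. A term $\tau$ specifies the product $s$ of the chosen conductors $p^j>q_p$, the sets $T_1,T_2,T_3$ of primes of the three types, and the conductors on $T_1$. Put $T=T_1\sqcup T_2\sqcup T_3$. The \emph{size} of $\tau$ is the least $R=R_0^{2^i}$, $i\ge0$, with $sq_T\le R$. There are at most $R^2$ terms of size $R$.

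We may evaluate each term of size $R$ at resolution $R^{C_0}$, for a large constant $C_0$, leaving unchanged any function whose resolution is already lower. To see this, fix $b$ and expand the term in $R^{O(1)}$ characters. Telescope over dyadic resolutions $R'\ge R^{C_0}$. By (ii), the Fourier coefficients at resolution $R'$ are at most $R'^{o(1)}$, and the measure on good $t$ satisfies Lemma \ref{real} with $M=R'^{o(1)}$. The total error is $\sum_RR^{O(1)-cC_0}=o(1)$.

Fix a good $t$ and a resolution. Let $\mathfrak p_b$ be the density of the real position under $\PP(\cdot\mid b)$ at that resolution. Define a measure $\mu_t$ on triples $\omega=(b,y,t')$ as follows. Choose $b$ from $\PP_t$, and $y$ with density $w(y)\mathfrak p_b(t+y^2)$. Then choose $t'$ from $\PP(\cdot\mid b)$, conditioned on the dyadic interval containing $t+y^2$. Since $w(y)\le2y$,
\begin{equation}\label{marginal}
\mu_t(b,t')\le\PP_t(b)\,\PP(t'\mid b).
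\end{equation}
The profile $h_b^\circ$ is a mixture of the profiles $f^\circ_{t',b}$. Therefore
\[
\Lambda_\tau(t)=\iint\ang{g_\tau(x),\Gamma_\tau(\omega,x)}\,d\mu_t(\omega)\,dx .
\]
Here $\|g_\tau\|_2^2=G(T_1\cup T_2)$, and $g_\tau$ depends on neither $\omega$ nor $T_3$. The function $\Gamma_\tau$ is built from $f_{t,b}(x-y)$ and $f_{t',b}$. The quantities $F,G,H$ now refer to the truncated profiles, which makes no difference for terms of size at most $Q/W$.

Suppose $\tau$ and $\tau'$ differ only in $T_3$. Start from Lemma \ref{first}, and tensor in the other primes using their stable bounds. At tiny primes not dividing $s$ use the bound $1$. At primes of types II and III, expand in an orthonormal basis and use Cauchy--Schwarz. This gives
\begin{equation}\label{TT}
|\ang{\Gamma_\tau(\omega,x),\Gamma_{\tau'}(\omega',x)}|\ll s^{-1/7}p_{T_2}^{-1}\,\mathsf k(b,b')\,a_\tau(\omega,x)\,a_{\tau'}(\omega',x),
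\end{equation}
where
\[
a_\tau=C^{|T|}\lambda_{T_3}\sqrt{F(T_1,T_3)H(T)},\qquad
\mathsf k=\Bigl(\E_{u\mid(d,s)}\,u1_{u\mid b-b'}\Bigr)\prod_{p\in T_1}\bigl(p^{-1/2}+1_{p\mid(d,b-b')}\bigr).
\]
For the factor $s^{-1/7}$ we used Lemma \ref{other}(b), and that every exponent in $s$ exceeds $100$. Note also that $\sum_{s>1}s^{-1/20}=o(1)$.

\subsection{Long terms}
\begin{lemma}[Terms of size exceeding $R_0$]
These terms contribute $o(1)$.
\end{lemma}

\begin{proof}
Fix the size $R$, the modulus $s$ and the cardinalities $k_i=|T_i|$. Put $\ell=\lceil K^{1+2\eta}/\log R\rceil$. We claim that, pointwise,
\[
\sum_{T_1,T_2}G\le R^{o(1)}\ell^{k_1+k_2},\qquad\max_{T_1}\sum_{T_3}F\le R^{o(1)}\ell^{k_3},\qquad\sum_{T_1,T_2,T_3}H\le R^{o(1)}\ell^{|T|}.
\]
For the uncentred components with $\ell>1$, apply Lemma \ref{level} to restrictions of the profiles, using (ii). If $\ell=1$, use instead that the $L^2$-norms are $O(e^{K_1})=R^{o(1)}$. Centring, or passing from $H_0$ to $H$, introduces elementary symmetric functions of numbers with sum at most $K^{1+\eta}$. The $j$th of these is at most $e^{K^{1+\eta}/\ell}\ell^j=R^{o(1)}\ell^j$. This proves the claim.

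By (iv) and \eqref{marginal}, we have $\int\mathsf k\,d\mu_t(\omega')\le R^{o(1)}p_{T_1}^{-1/2}$. Apply Schur's test in \eqref{TT}, then \eqref{lambda} and Cauchy--Schwarz. The terms in question total at most
\[
R^{o(1)}\max_\tau s^{-1/14}p_T^{-1/4}\ell^{|T|}.
\]
Since $\ell\le K^{1/6+3\eta}$ and $p>K^{3/4}$, we have $\ell p^{-1/4}\le p^{-1/40}$. As $sq_T>R^{1/2}$, the bound is $O(R^{-c}s^{-1/20})$. Sum over $s$, the $k_i$ and $R$.
\end{proof}

\subsection{Short terms}
\begin{lemma}[Terms of size $R_0$]
For each $s$, the terms of size $R_0$ satisfy
\[
\E_t\sum_\tau(\log K)^{|T|}|\Lambda_\tau(t)|\ll s^{-1/20}.
\]
\end{lemma}

\begin{proof}
Fix a good $t$. Absorb the weights and the phases of the $\Lambda_\tau$ into the $\Gamma_\tau$, and sum these functions over $T_3$. Apply Cauchy--Schwarz over $x$ and the remaining indices, with weights $\rho_{T_1\cup T_2}$. By Lemma \ref{centred}, the factor involving $g$ is $O(\ang s^{O(1)})$. The square of the other factor is
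\begin{equation}\label{second}
\sum_{T_1,T_2}\rho_{T_1\cup T_2}^{-1}\int\Bigl\|\int\sum_{T_3}\Gamma_\tau\,d\mu_t\Bigr\|_2^2dx,
\end{equation}
where we suppress the $O(1)^{|T_1|}$ choices of conductor. Expand the square using \eqref{TT}.

We first make the kernel independent of $T_1$. For non-tiny $p\le R_0$ with $p\mid d$ and $p\nmid s$, put
\[
c_p=\frac1{p\epsilon_p},\qquad\mathsf j_p(b,b')=1-c_p+c_p\,p1_{p\mid b-b'} .
\]
Pointwise, $p^{-1/2}+1_{p\mid b-b'}\le2\epsilon_p\mathsf j_p$. Also $\mathsf j_p-1$ is positive semidefinite. By the Schur product theorem, inserting the factors $\mathsf j_p$ with $p\notin T_1$ can only increase the quadratic form.

So we may replace $\mathsf k$ by $2^{|T_1|}\epsilon_{T_1}\E_u\,u1_{u\mid b-b'}$. Here $u$ is a random divisor of $(d,s)$, multiplied by each of the above primes independently with probability $c_p$. Let $r_u$ be the least modulus divisible by $u$. Since $\sum c_p\log p\ll K^{5/6}\log K$, we have $\E\ang{r_u}^{O(1)}\ll\ang s^{O(1)}$.

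Next use $\lambda_p^2=\rho_p\nu_p$ and Cauchy--Schwarz in $T_3$. Then use $\sqrt{FHF'H'}\le\frac12(FH'+F'H)$, and the symmetry between $\omega$ and $\omega'$. Since $1/(p\rho_p)\le\nu_p$ and $\epsilon_p/\rho_p=K^{-1/6}p^{-\eta}$, the expression \eqref{second} is
\[
\ll s^{-1/7}\,\E_u\iiint u1_{u\mid b-b'}\sum_{T_1}K^{-|T_1|/6}p_{T_1}^{-\eta+o(1)}\Bigl(\sum_{T_3}\rho_{T_3}F(T_1,T_3)\Bigr)\hat H(T_1)\,dx\,d\mu_t(\omega)\,d\mu_t(\omega').
\]
Here $F$ is evaluated at $(\omega,x)$, and $\hat H$ at $\omega'$.

Apply Lemma \ref{Hlemma} to $\hat H$, and fix $u$, $\omega'$, $Z$ and $V$. Now $T_1\subset V$. Let $S$ contain each $p\in V$ independently with probability $K^{-1/6}p^{-\eta/2}$. The weight on $T_1$ is at most $2^{-|T_1|}\PP(T_1\subset S)$.

By \eqref{marginal}, we may apply Lemma \ref{centred} with $r=Wsr_uq_S$ and the class $b\equiv b'\pmod u$. It bounds the integral over $x$ and $\omega$ by $O(\E_S\ang r^{O(1)})$. Because $|V|\le2K_1$,
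\[
\E_S\ang{q_S}^{O(1)}\le\exp\bigl(O(\sigma K^\eta K_1K^{-1/6})\bigr)\ll1 .
\]
Thus \eqref{second} is $\ll s^{-1/7+o(1)}\int\E[Z\mid t',b']\,d\mu_t(\omega')$. By \eqref{marginal}, the mean of this integral over $t$ is at most $\E_\PP Z\ll s^{o(1)}$. Taking square roots completes the proof.
\end{proof}

\subsection{The main term}
The last two lemmas show that all terms together contribute $o(1)$, apart from the one with $s=1$ and $T=\emptyset$. That term is the integral of
\[
f^\circ_{t,b}(x)(n)\;g^\circ_t(x+y)(b+dn+y_0)\;f^\circ_{t',b}(n+y_0^2),
\]
with the profiles reduced modulo $W$. The integral is over $t$, over $\mu_t$, over uniform $n,y_0$ modulo $W$, and over $0\le x<1-y$.

The integrand is nonnegative. By (v), Pinsker's inequality, \eqref{marginal} and $\PP(A^\circ)=1-o(1)$, each factor is at least $1/2$ outside a set of measure $o(1)$.

It remains to see that the total measure is $\gg1$. Let $R=R_0^{C_0}$, and let $t,t'$ be independent samples from $\PP(\cdot\mid b)$, with $b$ drawn from $\PP$. Since $w(y)\ge y$ on $[R^{-1/2},1]$, the total measure is
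\[
\gg\PP(2/R\le t'-t\le1/2).
\]
Now $|t-t'|\le1/2$ with probability at least $1/2$. By (ii), $|t-t'|\le2/R$ with probability $o(1)$. By symmetry the displayed probability is at least $1/5$.

So the left side of \eqref{vanish} is $\gg1$, contradicting Lemma \ref{transfer}. This proves Lemma \ref{count}, and with it Theorem \ref{main}.\qed

\section{Towards a power saving}\label{last}

One would like to prove $|A|\ll N^{1-c}$. Nothing stronger can hold, since there are square-difference-free sets of size at least $N^{3/4}$ \cite{Kr}. We have not proved such a bound, and the following remarks on the obstacle are heuristic.

Dividing by $\Theta$ removes the effect of single primes, but not that of pairs. Suppose $A$ is cut out by $K/\sigma$ constraints, each involving two primes of size about $\log N$ and each removing a proportion $\sigma$ of the residues. Our local estimates allow each pair to change the count by a relative amount $\sigma^{3/2}(\log N)^{-1/2}$. With $\sigma=K/\log N$, these amounts sum to more than $1$ once $K>(\log N)^{2/3}$.

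In this example the count is a product of positive factors, so nothing really goes wrong. For a general set, however, we do not know how to sum the higher-order interactions multiplicatively. A power saving seems to need either such a summation or an improvement of the exponent $1/4$ in Lemma \ref{first}.

\begin{thebibliography}{99}
\bibitem{Beh} F.~A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA \textbf{32} (1946).
\bibitem{Bl} T.~F. Bloom, \emph{A quantitative improvement for Roth's theorem on arithmetic progressions}, J. Lond. Math. Soc. \textbf{93} (2016).
\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. \textbf{390} (2021).
\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
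\bibitem{GMZ} J. Guo, C. Miao and G. Zhan, \emph{A multidimensional Szemer\'edi theorem in integers}, arXiv:2605.06360.
\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv:2307.01356.
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.
\bibitem{Kr} D. Krachun, \emph{Square-difference-free sets beyond the three-quarter barrier}, arXiv:2608.01325.
\bibitem{Le} M. Lewko, \emph{An improved non-linear Roth-type theorem in finite fields}, arXiv:2604.27501.
\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.
\bibitem{OAI} OpenAI, \emph{A power saving for square-difference-free sets}, preprint, 2026.
\bibitem{PP1} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024).
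\bibitem{PP2} S. Peluse and S. Prendiville, \emph{A polylogarithmic bound in the nonlinear Roth theorem}, Int. Math. Res. Not. (2022).
\bibitem{PPS} S. Peluse, S. Prendiville and X. Shao, \emph{Bounds in a popular multidimensional nonlinear Roth theorem}, arXiv:2407.08338.
\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA 2012.
\bibitem{Ra} A. Razborov, \emph{A simple proof of Bazzi's theorem}, ACM Trans. Comput. Theory \textbf{1} (2009).
\bibitem{SW} X. Shao and M. Wang, \emph{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, 2025.
\end{thebibliography}

\end{document}
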